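\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4,indentfirst}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{fact}[prop]{Fact}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Quat}{\operatorname{Quat}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\DD}{\mathbb D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\Ffl}{\mathcal F_{\rm flat}}
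\newcommand{\Fhol}{\mathcal F_{\rm hol}}
\newcommand{\Fhar}{\mathcal F_{\rm har}}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}

\begin{document}

\title{The homotopy type of spaces of locally convex curves\\ in spheres of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cL_n(1;q)$ be the space of locally convex curves in $\mathbb S^n$ whose lifted Frenet frame runs from $1$ to $q\in\Spin_{n+1}$. Its homotopy type is known for $n\le3$. For larger $n$, work of Goulart and Saldanha leaves open the two or four central values of $q$. We treat these for every $n$.

We prove that $\cL_n(1;q)$ is then homotopy equivalent to an explicit increasing union of complex projective varieties, an affine Springer fiber for the symmetric pair $(\mathrm{SL}_{n+1},\SO_{n+1})$. The proof uses Hitchin's equations on the disc. We deduce that $\cL_n(1;q)$ is obtained from $\Omega\Spin_{n+1}$ by attaching an explicit list of even dimensional cells. This gives its integral homology and proves a conjecture of Goulart and Saldanha. For $n=2,3$ the space is known to be a wedge of $\Omega\Spin_{n+1}$ and spheres. We show that this fails for every $n\ge4$.
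\end{abstract}

\section{Introduction}

Fix $n\ge2$ and write $N=n+1$. A curve $\gamma$ in $\mathbb S^n$ is \emph{locally convex} when $\det(\gamma,\gamma',\dots,\gamma^{(n)})$ is everywhere positive. Its Frenet frame lifts to a curve $\Gamma$ in $\Spin_N$ with
\begin{equation}\label{eq:lc}
\Gamma^{-1}\Gamma'=\sum_{j=1}^n\kappa_j\fa_j,\qquad \kappa_j>0,\qquad
\fa_j=e_{j+1}e_j^\top-e_je_{j+1}^\top.
\end{equation}
Let $\cL_n(1;q)$ be the space of such curves $\Gamma:[0,1]\to\Spin_N$ going from $1$ to $q$. It is contained in the space $\Omega\Spin_N(1;q)\simeq\Omega\Spin_N$ of all paths from $1$ to $q$. We use the Sobolev topology $H^r$ with $r$ large; the homotopy type is independent of $r$ \cite{GS1}.

By \cite{SS}, the problem of finding the homotopy type for arbitrary endpoints reduces to the case $q\in\Quat_N$, the finite group of elements lying over diagonal matrices. This group is generated by the elements $\hat a_j=\exp(\pi\fa_j)$. Its center $Z$ is also the center of $\Spin_N$. It is generated by $-1$ and, for odd $n$, by $\hat a_1\hat a_3\cdots\hat a_n$. Goulart and Saldanha constructed a CW complex equivalent to $\cL_n(1;q)$ and used it to prove the following \cite[Theorems 2 and 3, Corollary 1.1]{GS}.

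\begin{fact}\label{fact:GS}
Let $q\in\Quat_N$. The components of $\cL_n(1;q)$ are simply connected. There is an open subset $\cY_n(1;q)\subseteq\cL_n(1;q)$ whose inclusion in $\Omega\Spin_N(1;q)$ is a homotopy equivalence. If $q\notin Z$, then $\cL_n(1;q)$ itself has this property.
\end{fact}

For $q\in Z$ the homotopy type was found by Saldanha for $n=2$ \cite{Sa}, and by Alves, Goulart and Saldanha for $n=3$ \cite{AGS}. In both cases it is a wedge of $\Omega\Spin_N$ and infinitely many even dimensional spheres. For $n\ge4$ the components are known \cite{Sh}, but we know of no computation even of $H_2$. It is conjectured in \cite[Section 15]{GS} that neither $\cL_n(1;q)$ nor its component of non convex curves is equivalent to $\Omega\Spin_N$. The same section asks why the spheres found for $n=2,3$ all have even dimension.

\medskip

Our answer is expressed in terms of one matrix. Consider the $\mathfrak{sl}_2$-triple
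\[
E=\sum_{j=1}^n\sqrt{j(N-j)}\,e_je_{j+1}^\top,\qquad F=E^\top,\qquad
H=\operatorname{diag}(n,n-2,\dots,-n).
\]
The complex symmetric matrix
\[ \fe=E+F+iH \]
is nilpotent, with a single Jordan block. Let $K=\Spin_N/Z$. A loop $k:\RR/2\pi\ZZ\to K$ is \emph{polynomial} if the entries of $\Ad(k(t))$, acting on $N\times N$ matrices, are trigonometric polynomials. The polynomial loops with $k(0)=1$ form a space $\Omega_{\rm alg}K$, topologized as the direct limit over the degree. Set
\[
\cX_n=\Big\{k\in\Omega_{\rm alg}K\ \Big|\ k(t)\,\fe\,k(t)^{-1}\text{ has the form }\sum_{j\ge1}\phi_je^{ijt}\Big\}.
\]
Let $\cX_n(q)\subset\cX_n$ consist of the loops whose lift to $\Spin_N$ ends at $q\in Z$. This is an increasing union of complex projective varieties (Section~\ref{sect:cells}).

\begin{theo}\label{theo:model}
For every $n\ge2$ and $q\in Z$ there is a homotopy equivalence $\cX_n(q)\to\cL_n(1;q)$ which commutes, up to homotopy, with the inclusions in $\Omega\Spin_N(1;q)$.
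\end{theo}

The model yields a cell structure with as few cells as possible. Let $m=\lfloor N/2\rfloor$. For $1\le j\le n/2$ put $d_j=4j-2$ and $q_j=(-1)^j$. For odd $n$ also put $d_m=n-1$ and $q_m=\hat a_1\hat a_3\cdots\hat a_n$. Let $\hat\eta=\exp(\pi(F-E))\in Z$; this is the endpoint of the convex curves. For $\mu\in\NN^m$, where $\NN=\{0,1,2,\dots\}$, define
\[
\dim(\mu)=\mu_1d_1+\dots+\mu_md_m,\qquad q_\mu=\hat\eta\,q_1^{\mu_1}\cdots q_m^{\mu_m}\in Z.
\]

\begin{theo}\label{theo:cells}
Let $n\ge2$ and $q\in\Quat_N$. Up to homotopy, $\cL_n(1;q)$ is obtained from $\Omega\Spin_N$ by attaching one cell of dimension $\dim(\mu)$ for each $\mu\in\NN^m$ with $q_\mu=q$. Its integral homology is free abelian, with Poincar\'e series
\[
\prod_{j=1}^m\frac1{1-t^{d_j}}+\sum_{\mu:\ q_\mu=q}t^{\dim(\mu)}.
\]
\end{theo}

The first term is the Poincar\'e series of $\Omega\Spin_N$. Every $q\in Z$ equals $q_\mu$ for infinitely many $\mu$, and so we obtain the conjecture of \cite{GS}.

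\begin{coro}
For $n\ge2$ and $q\in Z$, neither $\cL_n(1;q)$ nor its component of non convex curves has the Betti numbers of $\Omega\Spin_N$.
\end{coro}

\begin{example}
For $n=2,3$ the cells of Theorem~\ref{theo:cells} match the spheres of \cite{Sa,AGS}. For $n=4$ we have $\hat\eta=-1$ and $(d_1,d_2)=(2,6)$. The added cells have dimensions $2,6,8,10,12,14,14,\dots$ for $q=1$, and $0,4,6,8,10,12,12,\dots$ for $q=-1$. For all $n\ge4$, the Hurewicz theorem gives $\pi_2(\cL_n(1;-\hat\eta))\cong\ZZ^2$.\hfill$\diamond$
\end{example}

One might expect the wedge decompositions of \cite{Sa,AGS} to persist in higher dimensions. They do not.

\begin{theo}\label{theo:wedge}
Let $n\ge4$ and $q\in Z$. There is no CW complex $Y$ such that $\cL_n(1;q)$, or its component of non convex curves, is homotopy equivalent to $\Omega\Spin_N\vee Y$.
\end{theo}

The proof of Theorem~\ref{theo:model} does not use itineraries. We regard a closed locally convex curve as the boundary value of a flat connection on the disc, and a point of $\cX_n$ as the boundary value of a Higgs bundle. Both kinds of objects deform to solutions of Hitchin's equations.

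Several ideas come from earlier work. The boundary model is the Fuchsian solution of \cite{Hi}, and its use as a boundary condition related to opers is familiar from \cite{GW}. For solutions on non compact surfaces see \cite{LM}. Harmonic extensions of globally positive curves of flags are constructed in \cite{RS}. Passing from real to complex symmetric matrices through an equation of gauge theory is the principle behind the proof of the Kostant--Sekiguchi correspondence in \cite{Ve}; see also \cite{CN}. A Hodge theoretic relation between homogeneous affine Springer fibers and spaces of sequences of flags is proposed in \cite{BBMY}. Our affine pavings use the method of \cite{LS,GKM}.

\smallskip

In Section~\ref{sect:families} we fix conventions. In Section~\ref{sect:flat} we define fillings and compare flat fillings with curves. Section~\ref{sect:hitchin} contains the analysis, and Section~\ref{sect:hol} describes holomorphic fillings. Theorem~\ref{theo:model} is proved in Section~\ref{sect:model}. In Section~\ref{sect:cells} we decompose $\cX_n$ and some auxiliary varieties into affine spaces. Theorems~\ref{theo:cells} and~\ref{theo:wedge} are proved in Sections~\ref{sect:homology} and~\ref{sect:wedge}. Section~\ref{sect:final} says what remains open.

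\section{Families of loops}\label{sect:families}

Let $G$ and $K_\CC$ be the images of $\mathrm{SL}_N(\RR)$ and $\SO_N(\CC)$ in $\mathrm{PGL}_N(\CC)$. Both retract onto $K$ by polar decomposition. In matrix computations we use local lifts, which are unique up to sign. Let $\fk$ and $\fp$ be the spaces of complex skew-symmetric matrices and of complex traceless symmetric matrices.

Some of our spaces are defined by growth conditions. We specify such a space by its \emph{families} over finite polyhedra $P$. A family is always continuous for $C^\infty$ convergence on compact sets. All constants and neighborhoods in its definition must be independent of the parameter. The families over simplices form a Kan complex, and \emph{weak equivalence} refers to these complexes. We use two standard criteria, in which $P'\subseteq P$ is an arbitrary subpolyhedron.
\begin{itemize}
\item[(A)] An inclusion $\mathcal A\subset\mathcal B$ is a weak equivalence if each family in $\mathcal B$ which lies in $\mathcal A$ over $P'$ can be deformed into $\mathcal A$, remaining in $\mathcal A$ over $P'$.
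\item[(B)] A map which forgets some data is a weak equivalence if, for each family over $P$, every choice of these data over $P'$ extends to $P$.
\end{itemize}

Let $\cL^\circ$ be the space of smooth loops $\Gamma:\RR/2\pi\ZZ\to K$ satisfying \eqref{eq:lc}. Then $\cL^\circ=K\times\cL^\circ_*$, where $\cL^\circ_*$ is defined by $\Gamma(0)=1$. Lifting and rescaling time embeds $\cL^\circ_*$ in $\bigsqcup_{q\in Z}\cL_n(1;q)$.

\begin{lemma}\label{lemma:closed}
This embedding is a weak equivalence.
\end{lemma}

\begin{proof}
The map from $\kappa=(\kappa_j)$ to the endpoint is a submersion, even for smooth variations supported in the interior. Indeed, a covector annihilating their image gives a skew-symmetric matrix $S=\Gamma^{-1}S_0\Gamma$ whose first subdiagonal vanishes identically. The equation $S'=[S,\Gamma^{-1}\Gamma']$ then forces the other subdiagonals to vanish, one after the other.

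For a compact family, one finite dimensional space of such variations suffices. Regard $\kappa$ as a function on the circle and move it linearly to its convolution with a narrow smooth bump. This change is uniformly small in $L^1$ and preserves a positive lower bound. By the implicit function theorem we restore the endpoint with a small variation, which depends continuously on all parameters. Criterion (A) applies.
\end{proof}

Let $\fb$ be the space of real traceless upper triangular matrices. Let $\cP$ be the space of smooth loops $g$ in $G$ with $g^{-1}g'\in F+\fb$. Write $g=\Gamma au$ with $\Gamma\in K$, $a$ positive diagonal and $u$ unipotent upper triangular. Then $g\in\cP$ exactly when $\Gamma\in\cL^\circ$ and $a$ conjugates the subdiagonal of $\Gamma^{-1}\Gamma'$ to $F$. This determines $a$ and leaves $u$ arbitrary. Hence $\cP\to\cL^\circ$ is a weak equivalence.

\section{Flat fillings}\label{sect:flat}

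Let $\DD$ be the open unit disc, with coordinate $z=e^{iw}$, $w=t+is$. A \emph{collar} is a set $0<s<s_0$. A \emph{germ} is a smooth map on a collar, considered up to shrinking the collar. A germ $f$ is \emph{small} if there is $\delta>0$ such that
\[ |(s\partial_t)^i(s\partial_s)^jf|\le C_{ij}\,s^\delta\qquad\text{for all } i,j\ge0. \]
We may always take $\delta<1$. A form $a\,dt+b\,ds$ is small if $sa$ and $sb$ are small. Our model form is
\[
\omega_0=\frac1s\Big(F\,dt-\frac H2\,ds\Big)=g_0^{-1}dg_0,\qquad g_0=e^{tF}s^{-H/2}.
\]
A \emph{filling} is a smooth $\mathfrak{sl}_N(\RR)$-valued $1$-form $\omega$ on $\DD$, together with a $K$-valued germ $\psi$, such that $\psi^{-1}\omega\psi+\psi^{-1}d\psi-\omega_0$ is small.

Write $\omega=A+\Phi+\bar\Phi$, where $A$ is skew-symmetric and $\Phi$ is a $\fp$-valued form of type $(1,0)$. The filling is \emph{flat} if $d\omega+\omega\wedge\omega=0$. It is \emph{holomorphic} if $\bar\partial_A\Phi=0$, and \emph{harmonic} if both conditions hold. Denote the three spaces by $\Ffl$, $\Fhol$ and $\Fhar$.

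Put $\fh=i(E-F)$, a Hermitian element of $\fk$. We have $[\fh,\fe]=2\fe$, $[\fh,\bar\fe]=-2\bar\fe$ and $[\fe,\bar\fe]=4\fh$. The components of $\omega_0$ are
\begin{equation}\label{eq:model}
A_0^{0,1}=\frac{i\fh}{4s}\,d\bar w,\qquad \Phi_0=\frac{\fe}{4s}\,dw.
\end{equation}
The frame $s^{-\fh/2}$ is holomorphic for $\bar\partial_{A_0}$, and in this frame $\Phi_0$ becomes $\frac14\fe\,dw$. Thus $\omega_0$ satisfies both equations.

Let $\cG$ be the space of $G$-valued germs $\tilde g$ such that $\tilde g^{-1}d\tilde g-\omega_0$ is small. A loop $g\in\cP$ defines the element $g(t)s^{-H/2}$ of $\cG$. A flat filling has $\omega=g^{-1}dg$ for a unique $g:\DD\to G$ with $g(0)=1$, and it defines the element $g\psi$ of $\cG$.

\begin{prop}\label{prop:flat}
The maps $\cP\to\cG\leftarrow\Ffl$ are weak equivalences.
\end{prop}

\begin{proof}
For the second map, fix $\tilde g$ and write $g=pk$ with $p$ positive symmetric and $k\in K$. The condition $g^{-1}\tilde g\in K$ prescribes the germ of $p$. So $\log p$ ranges over an affine space, in which we can use partitions of unity. The map $k$ ranges over the contractible group of maps $\DD\to K$ with $k(0)=1$. Criterion (B) applies.

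For the first map we use (A), in two steps. The first is a Drinfeld--Sokolov gauge transformation. Given $\tilde g\in\cG$, put $\gamma=\tilde ge_1$ and
\[ W=\tilde g^{-1}(\gamma,s\partial_t\gamma,\dots,s^n\partial_t^n\gamma). \]
Then $W$ differs by a small term from a constant positive diagonal matrix. So $W=\ell u$, with $u$ upper triangular, $\ell$ unipotent lower triangular and $\ell-1$ small. The logarithmic $t$-derivative of $\tilde gW$ vanishes below the first subdiagonal, and hence so does that of $\tilde g\ell$. There is therefore a unique positive diagonal $a\in G$, with $a-1$ small, for which $\tilde g\ell a$ satisfies
\begin{equation}\label{eq:oper}
s\,\tilde g^{-1}\partial_t\tilde g\in F+\fb.
\end{equation}
If $\tilde g$ already satisfies \eqref{eq:oper}, then $\ell a=1$. Deform $\tilde g$ by $\tilde g\exp(\theta\log(\ell a))$, $0\le\theta\le1$.

We may now assume \eqref{eq:oper}. Choose a smooth function $\chi(x)\ge x$, equal to $1$ for $x\le\frac12$ and to $x$ for $x\ge2$. For small $r>0$ set
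\[ \tilde g_r(t,s)=\tilde g(t,\sigma)(\sigma/s)^{H/2},\qquad\sigma=r\chi(s/r), \]
and set $\tilde g_0=\tilde g$. This operation fixes $g_0$ and all germs coming from $\cP$.

We check that $\tilde g_r^{-1}d\tilde g_r-\omega_0$ is small uniformly in $r$. For $s\ge r/2$ this holds because $\sigma/s$, its inverse and its $s\partial_s$-derivatives are bounded. For $s\le r/2$ the difference is $r^{-1}\Ad((s/r)^{H/2})\epsilon(t,r)\,dt$, where $\epsilon$ is small and upper triangular. After multiplication by $s$ this is $O((s/r)r^\delta)=O(s^\delta)$, and the derivatives obey the same bound. Finally, for $r>0$ the germ $\tilde g_r$ comes from the loop $\tilde g(\cdot,r)r^{H/2}\in\cP$.
\end{proof}

\section{Hitchin's equations}\label{sect:hitchin}

\begin{prop}\label{prop:hitchin}
The inclusions $\Ffl\supset\Fhar\subset\Fhol$ are weak equivalences.
\end{prop}

We treat the two inclusions together. A \emph{metric} for a flat filling is a map $h$ from $\DD$ to real positive symmetric matrices of determinant $1$. Let $\omega^h$ be the form $\omega$ written in the frame $h^{-1/2}$; it is flat. If $\omega=g^{-1}dg$, then $\omega^h$ is holomorphic exactly when $gh^{-1}g^\top$ is a harmonic map into $G/K$.

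A \emph{metric} for a holomorphic filling is a map $h:\DD\to\exp(i\,\mathfrak{so}_N)$. Write $\bar\partial_A$ and $\Phi$ in the frame $h^{-1/2}$, and let $\omega^h$ be the real form with these components. It is holomorphic. It is flat exactly when $h$ solves Hitchin's equation for the Higgs bundle $(\bar\partial_A,\Phi)$.

In both cases let $\tau(h)$ be the defect in the remaining equation. We measure it with the metric $h$ and the Euclidean metric of $\DD$. We recall three facts.

\smallskip
(i) \emph{On a closed disc contained in $\DD$, the equation $\tau(h)=0$ has a smooth solution with $h=1$ on the boundary.} In the flat case this is the Dirichlet problem for harmonic maps into a complete simply connected manifold of non positive curvature \cite{Ha}. In the holomorphic case, Donaldson \cite[Theorem 2]{Do} gives a unique Hermitian solution. Since $h\mapsto(h^\top)^{-1}$ preserves the problem, this solution lies in $\exp(i\,\mathfrak{so}_N)$.

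\smallskip
(ii) \emph{For any two metrics,}
\begin{equation}\label{eq:simpson}
\Delta\log\tr(h_1^{-1}h_2)\ge-C\big(|\tau(h_1)|+|\tau(h_2)|\big).
\end{equation}
In the holomorphic case this is \cite[Lemma 3.1]{Si}. In the flat case it is the chain rule for the function $\log\tr(u_1u_2^{-1})$ on $G/K\times G/K$. This function is Lipschitz. It is also convex, since along a geodesic it is the logarithm of a sum of exponentials with non negative coefficients.

\smallskip
(iii) \emph{In a conformal coordinate $x$, the equation $\tau(h)=0$ has the form}
\begin{equation}\label{eq:pde}
\Delta h=B(h,\nabla h)+R(x,h,\nabla h).
\end{equation}
Here $B=\sum_j(\partial_jh)h^{-1}(\partial_jh)$ in the flat case, and $B=4(\partial_{\bar x}h)h^{-1}(\partial_xh)$ in the holomorphic case. The term $R$ is affine in $\nabla h$ and smooth in $h$. It depends on $x$ only through $\omega$ and its first derivatives. Notice that $\tr B>0$ unless $\nabla h=0$.

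\begin{lemma}\label{lemma:solve}
Each flat or holomorphic filling has a unique metric $h$ such that $\tau(h)=0$ and $\psi^{-1}h\psi-1$ is small. For a family of fillings, these metrics form a family.
\end{lemma}

\begin{proof}
Since $\omega_0$ satisfies both equations, $|\tau(1)|\le C(1-|z|^2)^{\delta-2}$ for some $\delta\in(0,1)$. A computation gives
\[ \Delta(1-|z|^2)^\delta\le-4\delta(1-\delta)(1-|z|^2)^{\delta-2}. \]
Let $h_r$ be the solution (i) on $|z|\le r$. By \eqref{eq:simpson}, the maximum principle and $\det h_r=1$,
\begin{equation}\label{eq:C0}
0\le\log\frac{\tr h_r}{N}\le C(1-|z|^2)^\delta.
\end{equation}
So the $h_r$ take values in a fixed compact set of positive matrices, and $|h_r-1|\le C(1-|z|^2)^{\delta/2}$.

Next we need interior estimates. Consider \eqref{eq:pde} on a unit disc, with $\omega$ bounded in every $C^j$ norm and $h$ in this compact set. We claim that $(1-|x|)|\nabla h|$ is uniformly bounded. If not, take a sequence of counterexamples and rescale each at a maximum point of this function. We obtain solutions on larger and larger discs with $|\nabla h|\le2$ and $|\nabla h(0)|=1$. By linear elliptic estimates a subsequence converges in $C^2_{\rm loc}$ to a bounded solution of $\Delta h=B(h,\nabla h)$ on $\CC$. Its trace is bounded and subharmonic, hence constant. Then $\tr B=0$ and $\nabla h=0$, a contradiction. The claim follows, and linear elliptic estimates now bound all derivatives of $h$ on smaller discs.

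Thus a subsequence of $(h_r)$ converges to a solution $h$ on $\DD$ satisfying \eqref{eq:C0}. Around a point $(t,s)$ of the collar, take the disc of radius $s/2$, rescale it to unit size and use the gauge $\psi$. The interior estimates hold uniformly on these discs. There \eqref{eq:pde} can be read as a linear system for $\psi^{-1}h\psi-1$, with coefficients bounded in every $C^j$. Its inhomogeneous term $R(x,1,0)$ is $O(s^\delta)$ in every $C^j$. Schauder estimates show that $\psi^{-1}h\psi-1$ is small, with exponent $\delta/2$.

If $h_1$ and $h_2$ are two such solutions, then $\log(\tr(h_1^{-1}h_2)/N)$ is non negative, subharmonic and tends to $0$ at the boundary. Hence $h_1=h_2$. All the bounds are uniform in a family, so compactness and uniqueness give continuity in the parameter.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hitchin}]
Keep $\psi$ fixed and replace $\omega$ by $\omega^{h^\theta}$, $0\le\theta\le1$. By Lemma~\ref{lemma:solve} this is a deformation through flat, respectively holomorphic, fillings. It ends in $\Fhar$ and is stationary on $\Fhar$.
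\end{proof}

\section{Holomorphic fillings}\label{sect:hol}

For $c\in\CC^n$ let $\fe(c)=\fe+\sum_{j=1}^nc_j\bar\fe^{\,j}\in\fp$. This is Kostant's slice \cite{Ko}. The coordinate $c_j$ is the restriction of an invariant polynomial of degree $j+1$. At every point of the slice,
\[ \mathfrak{sl}_N(\CC)=[\mathfrak{sl}_N(\CC),\fe(c)]\oplus\operatorname{span}(\bar\fe,\dots,\bar\fe^{\,n}). \]
Taking symmetric parts and using $\dim\fp=\dim\fk+n$, we see that
\begin{equation}\label{eq:etale}
K_\CC\times\CC^n\to\fp,\qquad(k,c)\mapsto\Ad(k)\fe(c),
\end{equation}
is a local biholomorphism.

Let $\cH$ be the space of holomorphic maps $(k,c)$ from a neighborhood of the unit circle to $K_\CC\times\CC^n$ such that
\begin{equation}\label{eq:ext}
\phi=\Ad(k)\fe(c)\ \text{ extends holomorphically to $\DD$, with }\phi(0)=0.
\end{equation}
Let $\cH'\supset\cH$ be the space of holomorphic germs $(k,c)$ on a collar which satisfy \eqref{eq:ext} and for which each $s^{j+1}c_j$ is small. The substitution $w\mapsto w+ir$ preserves these bounds uniformly for small $r\ge0$. It preserves $\cH$, and for $r>0$ it takes $\cH'$ into $\cH$. So $\cH\subset\cH'$ is a weak equivalence.

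We use Bungart's form of the Oka principle \cite{Bu}: \emph{a holomorphic principal bundle over $\DD$ or $\CC$, whose structure group is a complex Banach Lie group, is holomorphically trivial.} We apply it to the group of continuous maps $P\to K_\CC$. It shows that families of holomorphic $K_\CC$-bundles over $\DD$ or $\CC$ have families of holomorphic frames.

Let $\widetilde{\mathcal F}$ be the space of holomorphic fillings together with a frame $f:\DD\to K_\CC$ such that $\bar\partial_Af=0$ and $f(0)=1$.

\begin{prop}\label{prop:hol}
There are weak equivalences $\Fhol\leftarrow\widetilde{\mathcal F}\to\cH'$.
\end{prop}

\begin{proof}
The frames $f$ exist in families. Two choices differ by a holomorphic map $\DD\to K_\CC$ with value $1$ at $0$, and such maps form a contractible group. So (B) applies to the first arrow.

For an element of $\widetilde{\mathcal F}$, write $\Phi=\frac14\Ad(f)\phi\,dw$. Since $dw=dz/(iz)$, the map $\phi$ is holomorphic on $\DD$ and vanishes at $0$. By \eqref{eq:model}, $s\Ad(\psi^{-1}f)\phi-\fe$ is small. By \eqref{eq:etale} there are unique germs $y$ in $K_\CC$ and $\tilde c$ in $\CC^n$, with $y-1$ and $\tilde c$ small, such that $s\Ad(\psi^{-1}f)\phi=\Ad(y)\fe(\tilde c)$. Put
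\begin{equation}\label{eq:k}
k=f^{-1}\psi\,y\,s^{-\fh/2},\qquad c_j=s^{-j-1}\tilde c_j.
\end{equation}
Then $\Ad(k)\fe(c)=\phi$. A continuous lift of a holomorphic map through \eqref{eq:etale} is holomorphic, so $(k,c)\in\cH'$. This defines the second arrow.

Conversely, fix $(k,c)\in\cH'$. Choose a germ $y$ with $y-1$ small. Choose a smooth $f:\DD\to K_\CC$ with $f(0)=1$ such that the germ $\psi=fks^{\fh/2}y^{-1}$ takes values in $K$. Define $A$ and $\Phi$ by $\bar\partial_Af=0$ and $\Phi=\frac14\Ad(f)\phi\,dw$. In the gauge $\psi$ the frame $ys^{-\fh/2}$ is holomorphic, so comparison with \eqref{eq:model} shows that we have a holomorphic filling. Hence the data forgotten by the second arrow are exactly $y$ and $f$.

Now $\log y$ ranges over a vector space. Write $f=f_1f_2$ with $f_1\in K$ and $f_2\in\exp(i\,\mathfrak{so}_N)$. Given $y$, the condition on $\psi$ prescribes the germ of $f_2$ and leaves $f_1$ free. Criterion (B) applies as in Proposition~\ref{prop:flat}.
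\end{proof}

\section{Proof of Theorem \ref{theo:model}}\label{sect:model}

Let $\cX^\circ=K\times\cX_n$ be the space of polynomial loops $k$ in $K$, not necessarily based, with $\Ad(k)\fe\in z\fp[z]$. The map $k\mapsto(k,0)$ embeds it in $\cH$.

We use the Iwasawa factorization \cite[Chapter 8]{PS}: \emph{a smooth loop in $K_\CC$ is uniquely and continuously a product $bu$, where $u$ is a loop in $K$ and $b$ extends holomorphically to $\DD$ with $b(0)\in\exp(i\,\mathfrak{so}_N)$.} If the loop is holomorphic near the circle, so are $u$ and $b$, by Schwarz reflection applied to $u$. The deformation in Step 3 below adapts the energy flow of \cite[Section 8.9]{PS}.

\begin{prop}\label{prop:poly}
The inclusion $\cX^\circ\subset\cH$ is a weak equivalence.
\end{prop}

\begin{proof}
Take a family $(k,c)$ in $\cH$ over $P$ which lies in $\cX^\circ$ over $P'$. By \eqref{eq:etale}, a deformation of $\phi$ which is uniformly small on the circle, and which preserves \eqref{eq:ext}, lifts uniquely to $\cH$.

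\emph{Step 1.} Move $\phi$ linearly to its Taylor polynomial of a large degree $D$. Nothing changes over $P'$. Now $c_j$ is a polynomial of degree at most $(j+1)D$.

\emph{Step 2.} Use $k$ as the transition function of a bundle over $\CC$. By the Oka principle there is a family $b$, holomorphic near $\overline\DD$ with $b(0)=1$, such that $bk$ extends holomorphically to $1-\epsilon<|z|<\infty$. Over $P'$ the map $b$ is entire. Entire maps with value $1$ at $0$ form a contractible group, so we can arrange that $b=1$ over $P'$. Using the homotopy $b(\theta z)k$, we may assume that $k$ itself extends to $1-\epsilon<|z|<\infty$.

\emph{Step 3.} Fix an integer $l>D$. For $0<\zeta\le1$ let
\[ k_\zeta(z)=k(z/\zeta)\,\zeta^{l\fh/2},\qquad c_{\zeta,j}(z)=\zeta^{l(j+1)}c_j(z/\zeta). \]
Then $\Ad(k_\zeta)\fe(c_\zeta)=\zeta^l\phi(z/\zeta)$, so $(k_\zeta,c_\zeta)\in\cH$. Also $c_\zeta\to0$ as $\zeta\to0$. Factor $k_\zeta=b_\zeta u_\zeta$. Contract $b_1$ to $1$, and then follow $(u_\zeta,c_\zeta)$ as $\zeta$ decreases.

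Over $P'$ we have $b_1=1$ and $c_\zeta=0$. There the Fourier modes of $u_\zeta^{-1}=k_\zeta^{-1}b_\zeta$ are bounded below. Since $u_\zeta$ is real, it is polynomial of bounded degree. So the family stays in $\cX^\circ$ over $P'$.

\emph{Step 4.} We claim that $u_\zeta$ is within $O(\zeta)$ of a trigonometric polynomial of bounded degree, uniformly on the circle and on $P$. We compute in the real orthogonal representation $\Ad$. Put
\[ \tilde k=kz^{-l\fh/2},\qquad v=z^{l\fh/2}u_\zeta^{-1}=\tilde k(z/\zeta)^{-1}b_\zeta(z). \]
The loop $v$ takes values in $K$. Let $y(z)=v(\zeta z)=\tilde k(z)^{-1}b_\zeta(\zeta z)$, so that the Fourier coefficients satisfy $y_j=\zeta^jv_j$.

Choose $p$, independent of the parameter, such that $\tilde k^{-1}$ is within $1/(2\sup|\tilde k|)$ of a Laurent polynomial with exponents at least $-p$. Since $b_\zeta(\zeta z)=\tilde ky$ has no negative modes, the part $y_{<-p}$ of $y$ with exponents below $-p$ satisfies $\|y_{<-p}\|\le\frac12\|y\|$ in $L^2$. Therefore
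\[ \|y_{<-p}\|\le\|y_{\ge-p}\|\le\zeta^{-p}\|v\|,\qquad
|v_{-p-j}|=\zeta^{p+j}|y_{-p-j}|\le\zeta^j\|v\|\quad(j\ge1). \]
The norm $\|v\|$ is a constant. As $v$ is real, the same bound holds for $v_{p+j}$. The claim follows.

\emph{Step 5.} Let $Q\subset\cX^\circ$ be the set of loops of degree at most $p'$, where $p'$ exceeds the degree bounds of Steps 3 and 4. It is a compact real algebraic set. So there is a retraction $\varrho$ onto $Q$ from a neighborhood of $Q$ in the space of continuous loops.

By Step 4, any sequence of loops $u_\zeta$ with $\zeta\to0$, at any parameters, has a subsequence converging uniformly to a polynomial loop. The limit lies in $Q$, since $c_\zeta\to0$ and \eqref{eq:ext} passes to uniform limits. Hence the distance from $u_\zeta$ to $Q$ tends to $0$ uniformly on $P$. For small $\zeta$, lift the segment from $\Ad(u_\zeta)\fe(c_\zeta)$ to $\Ad(\varrho(u_\zeta))\fe$. This deformation ends at $(\varrho(u_\zeta),0)$ and is stationary over $P'$. Criterion (A) applies.
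\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:model}]
We have obtained weak equivalences
\[
\cL^\circ\leftarrow\cP\to\cG\leftarrow\Ffl\leftarrow\Fhar\to\Fhol\leftarrow\widetilde{\mathcal F}\to\cH'\leftarrow\cH\leftarrow\cX^\circ.
\]
Each space maps to the free loop space of $K$, or equivalently to the space of $K$-valued germs. The map is the compact part of $\Gamma$, $g$, $\tilde g$, $\psi$ or $k$, as appropriate.

The arrows commute with these maps up to homotopy. Indeed, they change the loop only by factors which contract canonically to $1$. These are triangular matrices with positive diagonal, the matrices $s^{-H/2}$ and $s^{-\fh/2}$, the factor $y$ in \eqref{eq:k}, and maps defined on all of $\DD$ with value $1$ at $0$.

We thus get a weak equivalence $K\times\cX_n\to K\times\cL^\circ_*$ compatible with the inclusions in $K\times\Omega K$. Restrict it to $\{1\}\times\cX_n$ and project to $\cL^\circ_*$. The result is a weak equivalence compatible with the inclusions in $\Omega K=\bigsqcup_{q\in Z}\Omega\Spin_N(1;q)$. Now apply Lemma~\ref{lemma:closed}. Both $\cX_n(q)$ and the Hilbert manifold $\cL_n(1;q)$ have the homotopy type of CW complexes, so Whitehead's theorem completes the proof.
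\end{proof}

\section{Affine cells}\label{sect:cells}

Let $\Gr=K_\CC((z))/K_\CC[[z]]$ be the affine Grassmannian, an increasing union of projective varieties. The map $\Omega_{\rm alg}K\to\Gr$ is a homeomorphism, and $\Omega_{\rm alg}K\subset\Omega K$ is a homotopy equivalence \cite[Chapter 8]{PS}. For $\gamma\in\fp((z))$ consider the closed subset
\[ \Gr^\gamma=\{[g]\in\Gr\mid\Ad(g^{-1})\gamma\in\fp[[z]]\}. \]
The homeomorphism $k\mapsto[z^{\fh/2}k^{-1}]$ identifies $\cX_n$ with $X=\Gr^\fe$. We label the components of $\Gr$ by $q\in Z$ through this map.

Choose a basis $v_1,\dots,v_N$ of $\CC^N$ with
\[ \fe v_i=v_{i+1},\qquad\fh v_i=-2\rho_iv_i,\qquad v_i^\top v_j=\delta_{i+j,N+1},\qquad\rho_i=\tfrac{N+1}2-i, \]
where $v_{N+1}=0$. From now on all matrices refer to this basis. The matrix unit $E_{ij}$ has \emph{height} $i-j$. Let $\fk_r$ and $\fp_r$ be the parts of $\fk$ and $\fp$ of height $r$.

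A \emph{coweight} is a vector $\nu\in\RR^N$ with $\nu_{N+1-i}=-\nu_i$ and $\nu_i-\nu_j\in\ZZ$. It defines $z^\nu=\operatorname{diag}(z^{\nu_i})\in K_\CC((z))$. Put $\fk_{[\nu]}=\Ad(z^\nu)\fk[[z]]$ and $\fp_{[\nu]}=\Ad(z^\nu)\fp[[z]]$. We have $[z^\nu]\in X$ exactly when $\nu_1\ge\dots\ge\nu_N$. Call such a coweight \emph{admissible}, and define
\[ d(\nu)=2(\nu_1+\dots+\nu_m)-\nu_1+\nu_{m+1}\ \ge\ \nu_1. \]

The admissible coweights form a free commutative monoid on $m$ generators $\varpi_j$. For $j\le n/2$, the generator $\varpi_j$ has $j$ entries $1$, $j$ entries $-1$, and the remaining entries $0$. For odd $n$ there is also $\varpi_m=(\frac12,\dots,\frac12,-\frac12,\dots,-\frac12)$. In all cases $2d(\varpi_j)=d_j$.

The point $[z^\nu]$ corresponds to the loop $z^{-\nu}z^{\fh/2}$. The lift of $z^{\fh/2}=\exp(\frac t2(F-E))$ ends at $\hat\eta$. For $j\le n/2$, the loop $z^{-\varpi_j}$ is a full turn in $j$ orthogonal planes, so its lift ends at $(-1)^j$. For odd $n$, we have $z^{-\varpi_m}=\exp(\frac t2J)$, where $J$ is the orthogonal part of $F-E$. Since $F-E$ deforms to $\fa_1+\fa_3+\dots+\fa_n$ through invertible skew-symmetric matrices, the lift ends at $q_m$. To sum up,
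\begin{equation}\label{eq:label}
\nu=\sum_j\mu_j\varpi_j\quad\Longrightarrow\quad 2d(\nu)=\dim(\mu)\ \text{ and }\ [z^\nu]\in\cX_n(q_\mu).
\end{equation}

We use two gradings of $\mathfrak{sl}_N((z))$. One is the height. The other depends on a positive integer $M$ prime to $N$, and gives $z^rE_{ij}$ the \emph{weight} $Nr+M(i-j)$. Each grading defines an action of $\CC^*$ on $\Gr$ which fixes all the points $[z^\nu]$. The next lemma, for either grading, is the transversality argument of \cite{GKM}.

\begin{lemma}\label{lemma:GKM}
Let $\gamma\in\fp((z))$ be homogeneous. Let $V\subset K_\CC((z))$ be a pro-unipotent group whose Lie algebra $\fv$ is graded in positive degrees. Let $\fq\subset\fp((z))$ be a graded $V$-invariant subspace with $\Ad(V)\gamma\subset\gamma+\fq$. Assume that $\fv$ and $\fq$ have poles of bounded order, and that
\[ [\fv,\gamma]+(\fq\cap\fp_{[\nu]})=\fq. \]
If $\gamma\notin\fp_{[\nu]}$, then $V[z^\nu]\cap\Gr^\gamma$ is empty. Otherwise it is an affine space of dimension
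\begin{equation}\label{eq:dim}
\dim\fv/(\fv\cap\fk_{[\nu]})-\dim\fq/(\fq\cap\fp_{[\nu]}).
\end{equation}
\end{lemma}

\begin{proof}
The action of $\CC^*$ contracts the orbit $V[z^\nu]$ to $[z^\nu]$ and preserves the closed set $\Gr^\gamma$. This proves the first claim.

Suppose $\gamma\in\fp_{[\nu]}$. The map $v\mapsto\Ad(v^{-1})\gamma-\gamma$ defines a section of the homogeneous vector bundle over the orbit with fiber $\fq/(\fq\cap\fp_{[\nu]})$. Its zero set is our intersection. By hypothesis the section is transverse to zero at $[z^\nu]$. So the zero set is smooth of dimension \eqref{eq:dim} near that point, and by contraction everywhere. A smooth affine variety contracted to a point by $\CC^*$ is an affine space \cite{BB}.
\end{proof}

Let $U\subset K_\CC$ be the unipotent lower triangular subgroup, and let $S_\nu=U((z))[z^\nu]$. These sets partition $\Gr$. Write $\nu'\ge\nu$ if $\nu'-\nu$ is a sum of coroots which are positive for the upper triangular Borel subgroup; this implies $\nu'_1\ge\nu_1$. By \cite[Proposition 3.1]{MV}, \emph{we have $\overline{S_\nu}=\bigcup_{\nu'\ge\nu}S_{\nu'}$, and $\overline{S_\nu}\smallsetminus S_\nu$ is a hyperplane section of $\overline{S_\nu}$ in a projective embedding of $\Gr$.}

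\begin{lemma}\label{lemma:Cnu}
The set $C_\nu=X\cap S_\nu$ is empty unless $\nu$ is admissible. In that case $C_\nu\cong\CC^{d(\nu)}$, and $C_\nu\subset V_l[z^\nu]$ for large $l$, where
\[ V_l=\exp\Big(\bigoplus_{r\ge1}z^{-lr}\fk_r[[z]]\Big). \]
\end{lemma}

\begin{proof}
The centralizer of $\fe$ consists of polynomials in $\fe$, which are symmetric. So $\operatorname{ad}\fe:\fk_r\to\fp_{r+1}$ is injective. The characters of the diagonal torus on $\fp_{\ge1}$ are those on $\fk_{\ge1}$ together with $m$ more, those of $E_{N+1-i,i}$ for $i\le m$. Since $\dim\fp_1=m$, the map $\operatorname{ad}\fe:\fk_{\ge1}\to\fp_{\ge2}$ is bijective.

The map $U\to\fe+\fp_{\ge2}$, $u\mapsto\Ad(u^{-1})\fe$, is equivariant for contracting actions of $\CC^*$ and has invertible differential at $1$. It is therefore an isomorphism of varieties. In particular, if $u\in U((z))$ and $\Ad(u^{-1})\fe\in\fp_{[\nu]}$, then $u$ has poles of bounded order. So $C_\nu\subset V_l[z^\nu]$ for large $l$.

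Apply Lemma~\ref{lemma:GKM} with the height grading, $V=V_l$ and $\fq=\bigoplus_{r\ge1}z^{-lr}\fp_{r+1}[[z]]$. The terms containing $l$ cancel in \eqref{eq:dim}. What remains is the sum of $|\alpha(\nu)|$ over the characters $\alpha$ of $\fp_{\ge2}$, minus the same sum for $\fk_{\ge1}$. This equals $\sum_{i\le m}2\nu_i-\sum_{i\le m}(\nu_i-\nu_{i+1})=d(\nu)$.
\end{proof}

These cells do not form a CW decomposition of $X$: the closed unions of cells are infinite. We therefore also need compact approximations. Put
\[ \gamma_M=\fe+z^ME_{1N},\qquad X_M=\Gr^{\gamma_M}. \]
The element $\gamma_M$ has weight $M$. It has distinct eigenvalues, the $N$-th roots of $z^M$.

Let $I_M$ be the group whose Lie algebra $\fv$ is the part of $\fk((z))$ of positive weight. As $M$ is prime to $N$, no affine root has weight $0$. So $I_M$ is the pro-unipotent radical of an Iwahori subgroup, and its orbits $I_M[z^\nu]$ are the cells of a Bruhat decomposition of $\Gr$. Each component of $\Gr$ has $b_{2j}(\Omega\Spin_N)$ such cells of complex dimension $j$. Associate with $\nu$ the vector
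\[ x=N\nu-M\rho,\qquad x_{N+1-i}=-x_i. \]
A monomial $z^rE_{ij}$ lies in $\Ad(z^\nu)\mathfrak{gl}_N[[z]]$ exactly when its weight is at least $x_i-x_j$.

\begin{lemma}\label{lemma:XM}
The set $X_M$ is a projective variety, and its non empty intersections with the orbits $I_M[z^\nu]$ are affine spaces. Given $j$, there is a constant $C_0$ with the following property. For all large $M$, each such affine space of dimension at most $j$ is either a whole orbit, or satisfies $\min_ix_i<-nM/2+C_0$.
\end{lemma}

\begin{proof}
Let $\fq$ be the part of $\fp((z))$ of weight greater than $M$. We check the last hypothesis of Lemma~\ref{lemma:GKM} in each weight $e>M$. We use the pairing given by the constant term of the trace. Let $\xi\in\fp((z))$ have weight $-e$ and be orthogonal to $[\fv,\gamma_M]$ and to $\fp_{[\nu]}$. Then $[\xi,\gamma_M]=0$ and $\xi\in z\fp_{[\nu]}$. Each $\tr\xi^r$ lies in $z\CC[[z]]$ and has negative weight, so $\xi$ is nilpotent. It commutes with a matrix with distinct eigenvalues, so $\xi=0$, as required.

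Hence the intersection with $I_M[z^\nu]$ is an affine space if $x_{i+1}\le x_i+M$ for all $i$ modulo $N$, and is empty otherwise. There are finitely many such $\nu$, so $X_M$ is projective.

Let $y_1\ge\dots\ge y_N$ be the entries of $x/M$ in decreasing order. Then $y_{N+1-i}=-y_i$. The cyclic inequalities imply that all gaps $y_{i-1}-y_i$ are at most $1$.

The non zero characters of the torus on $\fk$ and $\fp$ take at $x$ the values $x_a+x_b$, with $a<b$ and $a\le b$ respectively. For each character, the weights of the corresponding monomials form a progression of step $N$. So \eqref{eq:dim} equals $\frac MN\Psi(y)+O(1)$, with an error bounded in terms of $N$, where
\begin{align*}
\Psi(y)&=\sum_{a<b}(y_a+y_b)_+-\sum_{a\le b}(y_a+y_b-1)_+\\
&=\sum_{a=1}^m\Big(\sum_{a<b<N+1-a}\min(y_a-y_b,1)-(2y_a-1)_+\Big)\\
&=\sum_{a=1}^m\ \sum_{b=a+1}^{N+1-a}\big(\min(y_a-y_b,1)-(y_{b-1}-y_b)\big).
\end{align*}
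The last line uses $(2y_a-1)_+=2y_a-\min(2y_a,1)$ and $2y_a=y_a-y_{N+1-a}$. All its terms are non negative.

Suppose that $\Psi(y)=0$ and $y\ne0$. The terms with $a=1$ show that, for each $b\ge2$, either $y_{b-1}-y_b=1$ or $y_{b-1}=y_1$. Since $N\ge3$, we have $y_{N-1}\le0<y_1$, so the last gap is $1$. By symmetry the first gap is $1$, and then all gaps are $1$. Thus $\Psi$ vanishes only at $y=0$ and $y=\rho$.

The possible vectors $y$ lie in a fixed compact polytope, on which $\Psi$ is piecewise linear. So $\Psi$ is at least a positive multiple of the distance to $\{0,\rho\}$. For a cell of dimension at most $j$, the vector $My$ is therefore within a bounded distance of $0$ or of $M\rho$. In the first case $\fq\subset\fp_{[\nu]}$ for large $M$, and the cell is the whole orbit. In the second case $\min_ix_i<-nM/2+C_0$.
\end{proof}

\section{Proof of Theorem \ref{theo:cells}}\label{sect:homology}

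In this section and the next we fix $q\in Z$. We restrict $\Gr$, $X$, $X_M$ and all coweights to the corresponding component of $\Gr$. For an integer $k$ let
\[ O_k=\bigcup_{\nu_1<k}C_\nu,\qquad T_k=X\smallsetminus O_k. \]
The set $O_k$ is open in $X$ and is a finite union of cells. These can be ordered so that the partial unions are closed in $O_k$. Hence $H_*(X,T_k)$, which is the Borel--Moore homology of $O_k$, is free on the classes $[C_\nu]$ with $\nu_1<k$.

\begin{lemma}\label{lemma:translate}
The map $H_*(T_k)\to H_*(\Gr)$ is surjective.
\end{lemma}

\begin{proof}
We have $\Ad(z^{-l\rho})\fe=z^l\fe$ and $z^{l\rho}S_\nu=S_{\nu+l\rho}$. So translation by $z^{l\rho}$ takes any given compact subset of $\Gr$ into $T_k$, if $l$ is a large multiple of $4$. As $|\pi_1(K)|$ divides $4$, this translation is homotopic to the identity of $\Gr$.
\end{proof}

\begin{prop}\label{prop:homology}
For $k>i/2$, the map $\Theta:H_i(X)\to H_i(\Gr)\oplus H_i(X,T_k)$ is an isomorphism.
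\end{prop}

\begin{proof}
The closure $\overline{C_\nu}$ is a projective variety, and its fundamental class maps to $[C_\nu]$. Together with Lemma~\ref{lemma:translate}, this shows that $\Theta$ is surjective. Let $r$ be the rank of its target, a free abelian group. Since $d(\nu)\ge\nu_1$, the target does not change when $k$ increases. We may thus assume $Nk\ge C_0$, where $C_0$ is given by Lemma~\ref{lemma:XM} for $j=i$.

Let $C\subset X$ be a compact set containing $\overline{O_k}$, and large enough for $H_i(C)$ to map onto the target of $\Theta$. It is enough to show that the image of $H_i(C)\to H_i(X)$ is generated by $r$ elements. For then $\Theta$ is injective on this image, and these images exhaust $H_i(X)$.

Take $M$ large and prime to $N$. Then $C\subset\Gr^{\fe+\theta z^ME_{1N}}$ for all $\theta\in[0,1]$. The matrix $E_{1N}$ is a multiple of $\bar\fe^{\,n}$. So a point of $\Gr^{\fe+\theta z^ME_{1N}}$, viewed as a polynomial loop, defines a point of $\cH$ in which $c_n$ is a multiple of $\theta z^{M+N}$ and the other $c_j$ vanish. Varying $\theta$ and using Proposition~\ref{prop:poly}, we see that the inclusion $C\to X$ factors up to homotopy through the inclusion $C\subset X_M$.

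Let $Y\subset X_M$ be the union of the cells with $\min_ax_a\ge-nM/2+Nk$. It is closed, because the condition says that $\Ad(g)\mathfrak{sl}_N[[z]]$ contains only weights at least $2Nk-nM$.

The set $C$ meets finitely many cells $C_\nu$. For large $M$ each of these lies in $I_M[z^\nu]$, by Lemma~\ref{lemma:Cnu}, and has $\min_ax_a=N\nu_1-nM/2$. Hence the compact set $X'=Y\cup C\subset X_M$ is the disjoint union of the closed set $Y$ and the open set $O_k$.

By Lemma~\ref{lemma:XM}, the cells of $Y$ of real dimension $i$ are whole Bruhat cells, so there are at most $b_i(\Gr)$ of them. It follows that $H_i(X')$ is free of rank at most $r$. The map $H_i(C)\to H_i(X)$ factors through $H_i(X')$, and we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:cells}]
For $q\notin Z$ the statement is contained in Fact~\ref{fact:GS}. Let $q\in Z$. By Theorem~\ref{theo:model}, Proposition~\ref{prop:homology} and \eqref{eq:label}, the map
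\[ H_*(\cL_n(1;q))\to H_*(\Omega\Spin_N) \]
is surjective. Its kernel is free, with one generator in degree $\dim(\mu)$ for each $\mu$ with $q_\mu=q$. This gives the homology.

By Fact~\ref{fact:GS}, the kernel is isomorphic to $H_*(\cL_n(1;q),\cY_n(1;q))$. The generator $\mu=0$ accounts for the contractible component of convex curves. The remaining component is simply connected, as is $\cY_n(1;q)\simeq\Omega\Spin_N$. Working upwards in degree, the relative Hurewicz theorem realizes each generator by a cell. The resulting complex maps to $\cL_n(1;q)$ by a homology isomorphism, which is a homotopy equivalence.
\end{proof}

\section{Proof of Theorem \ref{theo:wedge}}\label{sect:wedge}

Assume $N\ge5$ and use rational coefficients. The ring $R=H^*(\Gr)=H^*(\Omega\Spin_N)$ is a polynomial ring, and $R^2$ is spanned by the hyperplane class $\alpha$. By Lemma~\ref{lemma:translate}, $R$ injects into $H^*(T_k)$ for every $k$.

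Choose an admissible $\nu$ in our component with $\nu_1\ge2$ and $\nu_2>\nu_3$. This can be done by adding $2\varpi_2$ to any admissible coweight. Put $d=d(\nu)\ge2$.

\begin{lemma}\label{lemma:cup}
There is a class $\beta\in H^{2d-2}(X)$ which vanishes on $T_k$ for large $k$ and satisfies $\langle\alpha\beta,[\overline{C_\nu}]\rangle\ne0$.
\end{lemma}

\begin{proof}
Let $\nu'$ be obtained from $\nu$ by adding the simple coroot $(1,-1,0,\dots,0,1,-1)$. It is admissible, and $d(\nu')=d-1$. Put $\xi=z^{\nu_2-\nu_1-1}(E_{21}-E_{N,N-1})\in\fk((z))$. Then
\[ [\fe,\xi]=z^{\nu_2-\nu_1-1}(E_{31}+E_{N,N-2})\in\fp_{[\nu]},\qquad[[\fe,\xi],\xi]=0. \]
The first relation uses $\nu_2>\nu_3$, and the second uses $N\ge5$. So $\exp(a\xi)[z^\nu]\in C_\nu$ for all $a\in\CC$. As $a\to\infty$ this point tends to $[z^{\nu'}]$.

The set $O=\bigcup_{\nu''\le\nu'}C_{\nu''}$ is open in $X$, is a finite union of cells, and satisfies $\overline{C_\nu}\cap O\subset C_\nu\cup C_{\nu'}$. The boundary $\overline{C_\nu}\smallsetminus C_\nu$ is the support of a hyperplane section of $\overline{C_\nu}$, so it has pure dimension $d-1$. Its intersection with $O$ contains $[z^{\nu'}]$ and lies in $C_{\nu'}$, hence equals $C_{\nu'}$. Thus $\alpha\cap[\overline{C_\nu}]$ restricts to a positive multiple of $[C_{\nu'}]$ in $H_{2d-2}(X,X\smallsetminus O)$. Take $\beta$ to be the image of a class in $H^{2d-2}(X,X\smallsetminus O)$ which has value $1$ on $[C_{\nu'}]$.
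\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:wedge}]
The convex component does not affect cohomology in positive degrees, so both cases can be treated together. Suppose that a wedge decomposition exists. Let $\alpha'\in H^2(X)$ come from a generator of $H^2$ of the summand $\Omega\Spin_N$. Then $\alpha'$ is not nilpotent, and multiplication by $\alpha'$ has rank $\dim R^{2d-2}$ on $H^{2d-2}(X)$.

By Proposition~\ref{prop:homology} we can write $\alpha'=a\alpha+\beta_0$, with $\beta_0$ coming from $H^2(X,T_2)$. The groups $H^i(X,T_2)$ vanish for large $i$, so $\beta_0$ is nilpotent and $a\ne0$. Since $\overline{C_\nu}\subset T_2$, Lemma~\ref{lemma:cup} gives $\alpha'\beta\ne0$.

Now suppose that $\alpha'(\xi+b\beta)=0$, with $\xi\in R^{2d-2}$ and $b\in\QQ$. Restricting to $T_k$ for large $k$ gives $a\alpha\xi=0$ in $R$. Hence $\xi=0$, and then $b=0$. So multiplication by $\alpha'$ has rank at least $\dim R^{2d-2}+1$, a contradiction.
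\end{proof}

\section{Final remarks}\label{sect:final}

The cells have a simple geometric meaning. The center of $C_\nu$ is the one-parameter subgroup $z^{-(\nu+\rho)}$, whose frequencies $\nu_i+\rho_i$ are distinct. It is conjugate to a closed Frenet frame with constant curvatures $\kappa_j$. So the added cells are indexed by the frequencies of closed locally convex curves in projective space with constant curvatures. Their dimensions are even because they are complex cells, which answers the question raised in \cite{GS}.

Theorem~\ref{theo:model} determines the attaching maps in Theorem~\ref{theo:cells}, but we have not found a closed formula for them. Theorem~\ref{theo:wedge} shows that they are not all trivial when $n\ge4$. It would be interesting to compute the full cohomology ring of $\cX_n(q)$. It would also be interesting to compare its cells with the itineraries formed by parity alternating permutations in \cite{GS}.

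\end{document}
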